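# Three Hadamard blocks match a Gaussian matrix: optimal dimension reduction in $O(d\log d)$ time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $m$ random rows of $HD_3HD_2HD_1$ satisfy Gordon's theorem for every subset $T$ of the sphere: $m=O(\mathrm w(T)^2/\varepsilon^2)$ rows give distortion $\varepsilon$ on a symmetric set of Gaussian width $\mathrm w(T)$. There are no logarithmic factors and no restriction on the size of $T$. This answers a question of Sun and Xu, who showed that two blocks do not suffice. It also removes the $\sqrt d$ barrier for fast Johnson–Lindenstrauss transforms and for fast restricted isometries. Both now have the optimal number of rows and $O(d\log d)$ multiplication time in the whole parameter range.

## 1. Introduction

Let $d=2^r$ and $G=\mathbb F_2^r$. Let $H_{xy}=d^{-1/2}(-1)^{x\cdot y}$ be the Walsh–Hadamard matrix. Let $D_1,D_2,D_3$ be diagonal matrices of uniform random signs and let $\Omega$ be a uniform $m$-element subset of $G$, all independent. Put
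$$A=HD_3HD_2HD_1,\qquad \Phi=\sqrt{d/m}\;P_\Omega A,$$
where $P_\Omega$ is restriction to $\Omega$. Applying $\Phi$ takes $O(d\log d)$ operations. The Gaussian width of $T\subset\mathbb R^d$ is $\mathrm w(T)=\mathbb E\sup_{t\in T}g\cdot t$, where $g$ is a standard Gaussian vector.

**Theorem 1.1.** There are absolute constants $C,c>0$ with the following property. Let $1\le m\le d$, let $T\subset\mathbb S^{d-1}$ be nonempty, and let $1\le u\le d^{c}$. Then, with probability at least $1-e^{-u}$,
$$\sup_{t\in T}\big|\,\|\Phi t\|_{\ell_2}-1\big|\le C\,\frac{\mathrm w(T)+\sqrt u}{\sqrt m}.$$

Up to the constant, this is Gordon's bound for a dense Gaussian matrix [Gor].

**Corollary 1.2.** Let $0<\varepsilon<1$ and $m\le d$.

(a) *Fast Johnson–Lindenstrauss transform.* If $m\ge C\varepsilon^{-2}\log n$, then $\Phi$ preserves the distances among any given $n\ge3$ points to within $1\pm\varepsilon$, with probability at least $1-e^{-\min(\log n,\,d^c)}$.

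(b) *Fast restricted isometry.* If $m\ge C\varepsilon^{-2}s\log(ed/s)$, then $\Phi$ preserves the norms of all $s$-sparse vectors to within $1\pm\varepsilon$, with probability at least $1-e^{-\min(s\log(ed/s),\,d^c)}$.

(c) *Fast Kashin embedding.* With probability at least $1-Ce^{-d^c}$, all $x\in\mathbb R^d$ satisfy $\|x\|_{\ell_1}+\|Ax\|_{\ell_1}\ge c\sqrt d\,\|x\|_{\ell_2}$. So $x\mapsto(x,Ax)$ embeds $\ell_2^d$ in $\ell_1^{2d}$ with constant distortion in time $O(d\log d)$.

(d) *Arbitrary failure probability.* If $0<\delta<1$ and $m\ge C\varepsilon^{-2}\log(2/\delta)$, there exists a distribution on the possible values of $\Phi$ under which $\mathbb P\{|\|\Phi x\|_{\ell_2}-1|>\varepsilon\}\le\delta$ for every unit vector $x$.

Other dimensions are handled by padding with zeros. The distribution in (d) comes from the minimax theorem and is not explicit.

### Previous results

*Optimal dimension in a restricted range.* Ailon and Chazelle [AC] obtained $m=O(\varepsilon^{-2}\log n)$ in time $O(d\log d)$ for $m$ up to about $d^{1/3}$. Ailon and Liberty [AL1] reached $m\le d^{1/2-a}$ for any fixed $a>0$. Later constructions [BK, JPSSS, Ch] also stop near the square root. For example, that of Jain, Pillai, Sah, Sawhney and Smith runs in time $O(d\log d)$ when $\log n\le\varepsilon\sqrt d$, up to logarithms. Ailon and Rauhut [AR] proved the analogue of (b) for $s$ below about $\sqrt d$.

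*The whole range, with extra rows.* Ailon and Liberty [AL2] and Krahmer and Ward [KW] allow all $n$, at the price of logarithmic factors in $m$. For the subsampled Hadamard matrix, Burstein, Iosevich and Krause [BIK] recently proved the restricted isometry property with $C_\varepsilon s\log(2s)\log(2ed/s)$ rows. For that matrix the extra factor $\log s$ is in general necessary [BLLMR].

*General sets.* Oymak, Recht and Soltanolkotabi [ORS] obtained Gordon's bound with one block and a loss of $\log^4d$. Sun and Xu [SX] proved that for the present matrix $\Phi$ and symmetric $T$ it suffices to take
$$m\ge C\varepsilon^{-2}\mathrm w(T)^2\log^2\tfrac e\delta\,\log^4\!\big(e+\tfrac{\mathrm w(T)}{\varepsilon}\log\tfrac e\delta\big).$$
Their Question I asks whether the Gaussian bound can be attained. Yang [Y] attained it, with two blocks, when $T$ is the sphere of a single subspace.

### Sharpness

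The order of $m$ is optimal already for finite sets [LN] and for subspaces [NN]. Three blocks cannot be replaced by two [SX, Theorem 1.3].

Some restriction $u\le d^c$ is also necessary. Let $r$ be large and even, let $m=d/2$, and let $t$ be the normalized indicator of a subspace of size $\sqrt d$. With probability $8^{-\sqrt d}$ all the signs that $t$ meets are positive, and then $At$ has $\sqrt d$ nonzero coordinates. The sample misses them with probability at least $3^{-\sqrt d}$. So the conclusion fails for $u=4\sqrt d$.

### Method

Below the square root, one bounds the largest coordinate after each block. Above it, large coordinates really occur. We instead bound the *number of possible patterns* of large coordinates, and call a set *tame* if there are few patterns at every height.

The main new tool is a deterministic splitting theorem (Section 4). Every unit vector equals $v+Hw$, where $v$ lies in a fixed tame set and $w$ lies in a fixed set with few patterns at large heights. One random block gives all vectors of a tame set subgaussian coordinates, up to a small error (Section 5). Together these facts show that two blocks make any set of at most $e^{cd}$ vectors tame, and that three blocks make it flat (Section 6). Sections 7 and 8 remove the remaining loss.

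Section 3 uses Maurey's empirical method, as in [RV1]. Section 4 is in the spirit of weak regularity and Hahn–Banach decompositions [FK, Gow]. Section 7 adapts the use of Pisier's inequality and added noise in [SX], and the extrapolation argument of [BT, Tr].

## 2. Conventions

The letters $C,c$ and the constants in $\lesssim$ are absolute. "Small" means below a sufficiently small absolute constant. "Dyadic" means in $\{1,2,4,\dots\}$.

**Norms.** Vectors are functions on $G$, which carries the uniform probability measure $\mu$. The norms $\|f\|_p$ and the inner product $\langle f,g\rangle$ are taken with respect to $\mu$, and $\|f\|=\|f\|_2$. The unit balls of $\|\cdot\|$ and $\|\cdot\|_\infty$ are $B$ and $B_\infty$. Products of vectors are pointwise. The matrix $H$ is a self-adjoint isometry.

Let $[f]_\lambda$ be $f$ clipped to $[-\lambda,\lambda]$, and let $S_\lambda f=f-[f]_\lambda$. Then $\|S_\lambda f\|$ is the distance from $f$ to $\lambda B_\infty$, so
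$$\|S_{\lambda+\lambda'}(f+f')\|\le\|S_\lambda f\|+\|S_{\lambda'}f'\|.\tag{1}$$
If a random variable satisfies $\mathbb P\{|X|>s\}\le2e^{-s^2/2b^2}$ for all $s\ge0$, then
$$\mathbb E(S_\tau X)^2\le4b^2e^{-\tau^2/2b^2}.\tag{2}$$
For a random sign diagonal $D$, each coordinate of $HDf$ has the law of the Rademacher sum $X_f=d^{-1/2}\sum_x\xi_xf(x)$. It satisfies (2) with $b=\|f\|$.

**Rates.** The *rate* of a finite set is $\operatorname{rate}(\mathcal N)=d^{-1}\log|\mathcal N|$. Put
$$K_\sigma=\{z\in B:\|z\|_1\le\sqrt\sigma\},\qquad \|f\|_{[\sigma]}=\max_{\mu(E)\le\sigma}\|1_Ef\|.$$
Suppose $\sigma d$ is an integer. Take a $\frac12$-net, of size at most $5^{\sigma d}$, of the unit sphere on each set of $\sigma d$ coordinates. Their union $Z_\sigma\subset K_\sigma$ satisfies
$$\operatorname{rate}(Z_\sigma)\le\sigma\log(5e/\sigma),\qquad\|f\|_{[\sigma]}\le2\max_{z\in Z_\sigma}\langle f,z\rangle.\tag{3}$$

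**Concentration.** Let $\rho=m/d$, and let $D,D'$ be independent sign diagonals. For fixed $f,g$ and $\nu\ge1/d$, each of the following holds with probability at least $1-e^{-\nu d}$; see [BLM, RV2, Ho].

- **(P1)** Hoeffding: $|\langle f,Dg\rangle|\lesssim\sqrt\nu\,\|fg\|$.
- **(P2)** Talagrand: if $F\ge0$ is convex and 1-Lipschitz for $\|\cdot\|$, then $F(Df)$ is within $C\sqrt\nu\,\|f\|_\infty$ of both $\mathbb EF(Df)$ and $(\mathbb EF(Df)^2)^{1/2}$.
- **(P3)** Hanson–Wright: $|\langle Df,HD'g\rangle|\lesssim\sqrt\nu\,\|f\|\|g\|+\nu\|f\|_\infty\|g\|_\infty$.
- **(P4)** Bernstein, without replacement: $|\langle1_\Omega-\rho,f\rangle|\lesssim\sqrt{\rho\nu}\,\|f\|+\nu\|f\|_\infty$.

Replacing $\nu$ by $C\nu$, each holds simultaneously over any family of rate $O(\nu)$. Fix
$$\gamma=10^{-3},\qquad c_0=\gamma/40,\qquad\nu_*=d^{c_0-1}.$$
We write *whp* for "with probability at least $1-d^Ce^{-\nu_*d}$".

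**Tame sets.** A finite set $\mathcal N$ is a *$(\lambda,\theta)$-net* of $Y$ if $Y\subset\mathcal N+\lambda B_\infty+\theta B$. Choosing one point of $Y$ from each cell that meets $Y$ gives a $(2\lambda,2\theta)$-net that is contained in $Y$ and is no larger.

For bounded $Y$, let $e_\lambda(Y)$ be the least $\theta$ for which $Y$ has a $(\lambda,\theta)$-net $\mathcal N$ such that
$$\mathcal N=\{0\}\qquad\text{or}\qquad\lambda\sqrt{\nu_*+\operatorname{rate}(\mathcal N)}\le\theta.$$
The minimum exists by compactness. If $Y\subset B$, then $e_\lambda(Y)=0$ for $\lambda\ge\sqrt d$.

**Definition.** A set $Y\subset B$ is *$\eta$-tame* if $Y\subset Y'+\eta B$ for a finite set $Y'$ with
$$\sqrt{\nu_*+\operatorname{rate}(Y')}+\sum_{\lambda\text{ dyadic}}e_\lambda(Y')\le\eta.$$
When $\eta\le1$ we may discard unused points and assume $Y'\subset2B$.

## 3. Nets after one block

**Lemma 3.1.** Let $0<\sigma\le\frac12$ and $\lambda\ge1$. Then $HK_\sigma$ has a $(\lambda,\sigma)$-net of rate $\lesssim\sigma\lambda^{-2}\log^2(\lambda/\sigma)$. If $\lambda\ge\sqrt{\sigma d}$, then $\{0\}$ is such a net.

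*Proof.* For $z\in K_\sigma$, the vector $Hz$ is a convex combination of the $2d$ functions $\pm\sqrt{\sigma d}\,\chi$, where $\chi$ runs over the characters of $G$. This gives the last claim.

Suppose $\lambda<\sqrt{\sigma d}$. Put $\ell=\log(\lambda/\sigma)$ and $N=\lceil8\sigma d\lambda^{-2}\ell\rceil$. Let $f$ be the average of $N$ independent samples from the convex combination. By Hoeffding's inequality, each coordinate of $Hz-f$ satisfies (2) with $b^2=\lambda^2/(8\ell)$. Hence $\mathbb E\|S_\lambda(Hz-f)\|^2\le\lambda^2e^{-4\ell}\le\sigma^2$. So the possible averages form a net. There are at most $(e+2ed/N)^N\le e^{CN\ell}$ of them. ∎

**Lemma 3.2.** Let $T\subset B$ have rate at most $\kappa$, where $\nu_*\le\kappa\le\frac12$. Whp, for every $\lambda\ge1$, the set $HDT$ has a $(\lambda,C\kappa)$-net of rate $\lesssim\kappa\lambda^{-2}\log^2(\lambda/\kappa)$, and
$$e_\lambda(HDT)\lesssim\sqrt\kappa\log(\lambda/\kappa)+\min(\lambda,\sqrt{\kappa d})\sqrt{\nu_*}.\tag{4}$$

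*Proof.* Put $\tau=C\sqrt{\log(1/\kappa)}$ and fix $t\in T$. By (2), the set $\mathcal D$ of sign diagonals $D'$ with $\|S_\tau HD't\|\le\kappa$ has probability at least $\frac12$. The function $\Delta(D)=\min_{D'\in\mathcal D}\|(D-D')t\|_1$ vanishes on $\mathcal D$. Flipping the sign at $x$ changes it by at most $2|t(x)|/d$. The bounded differences inequality gives $\Delta(D)\lesssim\sqrt\kappa$ with probability at least $1-e^{-2\kappa d}$. Also $\|(D-D')t\|\le2$. So whp, for an absolute constant $C_1$,
$$HDT\subset C_1HK_\kappa+\tau B_\infty+\kappa B.$$
For $\lambda\ge2\max(\tau,C_1)$, apply Lemma 3.1 at height $\lambda/(2C_1)$. For smaller $\lambda$, the set $HDT$ is itself a net of the stated rate. Since $\tau\lesssim\sqrt{\kappa d}$, the net is $\{0\}$ once $\lambda\ge C\sqrt{\kappa d}$. This gives (4). ∎

The bound (4) is not summable over the $\log d$ heights. The next theorem deals with all large heights at once.

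## 4. The splitting theorem

**Theorem 4.1.** For each dyadic $\Lambda\in[2,\sqrt d]$ there are sets $V,W\subset B$ such that:

(a) every $f\in B$ can be written $f=v+Hw$ with $v\in V$, $w\in W$, and
$$\|v\|^2\le\langle v,f\rangle,\qquad\|w\|^2\le\langle Hw,f\rangle;$$

(b) $V$ is $C\Lambda^{-1/8}$-tame;

(c) $\sum_{\lambda\ge\Lambda,\ \lambda\text{ dyadic}}e_\lambda(W)\lesssim\Lambda^{-1/8}$.

*Proof.* Let $\lambda$ run over the dyadic numbers in $[\Lambda,\sqrt d]$. Write $\sigma=\lambda^{-2}$ and $\theta=\lambda^{-1/8}$. By Lemma 3.1, $HK_\sigma$ has a $(2\lambda^{3/8},2\sigma)$-net $\mathcal N_\lambda\subset B$ of rate $\lesssim\lambda^{-11/4}\log^2\lambda$. We take $\mathcal N_\lambda=\{0\}$ if $\lambda^{11/4}\ge d$. For each $z\in Z_\sigma$ write
$$Hz=n_z+\phi_z+r_z,\qquad n_z\in\mathcal N_\lambda,\quad\phi_z=[Hz-n_z]_{2\lambda^{3/8}},\quad\|r_z\|\le2\sigma.\tag{5}$$
Let $\mathcal A_\lambda=\{\pm\theta^{-1}\phi_z:z\in Z_\sigma\}$. This set has rate $\lesssim\lambda^{-2}\log\lambda$. Its elements satisfy $\|a\|_\infty\le2\sqrt\lambda$ and $\|a\|\le2/\theta$. Define
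$$\mathcal A=\bigcup_\lambda\mathcal A_\lambda,\qquad\mathcal P=\{h:\langle h,a\rangle\le1\ \text{for all }a\in\mathcal A\},$$
$$V=B\cap\operatorname{conv}\mathcal A,\qquad W=H(B\cap\mathcal P).$$

(a) Let $h$ be the point of $\mathcal P$ nearest to $f$, and let $v=f-h$. Then $\langle v,h\rangle=\max_{h'\in\mathcal P}\langle v,h'\rangle\ge0$. Hence $\|v\|^2\le\langle v,f\rangle$ and $\|h\|^2\le\langle h,f\rangle$, so $v,h\in B$. The maximum is therefore at most 1, and the bipolar theorem gives $v\in\operatorname{conv}\mathcal A$. Take $w=Hh$.

(b) Let $\mathcal M_\lambda$ be the set of averages of $\lceil4\theta^{-4}\rceil$ elements of $\mathcal A_\lambda$. By random sampling, $\operatorname{conv}\mathcal A_\lambda\subset\mathcal M_\lambda+\theta B$. Also $\mathcal M_\lambda\subset2\sqrt\lambda B_\infty$ and $\operatorname{rate}(\mathcal M_\lambda)\lesssim\lambda^{-3/2}\log\lambda\lesssim\lambda^{-5/4}$.

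Put $Y'=\sum_\lambda\mathcal M_\lambda$, which has rate $\lesssim\Lambda^{-5/4}$. Since $V\subset\sum_\lambda\operatorname{conv}\mathcal A_\lambda$, we have $V\subset Y'+C\Lambda^{-1/8}B$.

Let $s$ be dyadic. The summands of $Y'$ with $\lambda\le s^2/64$ add up to a subset of $sB_\infty$. The others add up to an $(s,0)$-net of $Y'$ of rate $\lesssim\max(\Lambda,s^2)^{-5/4}$. This net is $\{0\}$ when $s\ge8d^{1/4}$. Thus
$$\sqrt{\nu_*+\operatorname{rate}(Y')}+\sum_se_s(Y')\lesssim\sum_ss\max(\Lambda,s^2)^{-5/8}+d^{1/4}\sqrt{\nu_*}\lesssim\Lambda^{-1/8}.$$

(c) It suffices to show $e_\lambda(W)\lesssim\theta$. Let $h\in2(B\cap\mathcal P)$. The set $\{|Hh|>\lambda\}$ has measure at most $4\sigma$, and $|\langle h,\phi_z\rangle|\le2\theta$. So (3) and (5) give
$$\|S_\lambda Hh\|\le2\|Hh\|_{[\sigma]}\lesssim\theta+\max_{n\in\mathcal N_\lambda}|\langle h,n\rangle|.\tag{6}$$
If $\lambda^{11/4}\ge d$, this shows that $\{0\}$ is a $(\lambda,C\theta)$-net of $W$.

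Suppose $\lambda^{11/4}<d$. Given $h\in B\cap\mathcal P$, start with $g=0$. While some $n\in\pm\mathcal N_\lambda$ has $\langle h-g,n\rangle>\theta$, add $\theta n$ to $g$. Each step lowers $\|h-g\|^2$ by at least $\theta^2$, so there are at most $\theta^{-2}$ steps. The possible final vectors $g$ therefore have rate
$$\lesssim\lambda^{1/4}(\lambda^{-11/4}\log^2\lambda+1/d)\lesssim\lambda^{-9/4}.$$
If $h$ and $h'$ give the same $g$, then $|\langle h-h',n\rangle|\le2\theta$ for all $n\in\mathcal N_\lambda$, and (6) gives $\|S_\lambda H(h-h')\|\lesssim\theta$. Choosing one $Hh$ for each $g$ gives a $(\lambda,C\theta)$-net of $W$. Since also $\nu_*\le\lambda^{-9/4}$, we get $e_\lambda(W)\lesssim\theta$. ∎

## 5. Flattening and sampling tame sets

A *half-space* $E\subset G$ is a level set of a nontrivial character. Write $\|f\|_E=\sqrt2\,\|1_Ef\|$.

**Lemma 5.1.** Consider a finite family of tuples $(f_0,\dots,f_J)$, with $J\le d$. Suppose that in each tuple the $f_j$ have disjoint supports, $\|f_j\|_\infty\le\lambda_j$, and the sum $f=\sum_jf_j$ has $\|f\|\le10$. Suppose the set of tails $(f_j,\dots,f_J)$ has rate at most $\nu_j$. Here $\lambda_j\ge1$ and $\nu_j\ge\nu_*$. Then whp, for all tuples, all half-spaces $E$ and all $a\ge0$,
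$$\Big|\,\|(\pm HDf-a)_+\|_E-\big(\mathbb E(X_f-a)_+^2\big)^{1/2}\Big|\lesssim\sum_j\lambda_j\sqrt{\nu_j}.$$

We call the last sum the *cost* of the family.

*Proof.* By symmetry it suffices to treat the plus sign. Put $g_j=HD(f_j+\dots+f_J)$ and $g_{J+1}=0$. Let $X_0,\dots,X_J$ be independent auxiliary variables with the laws of $X_{f_0},\dots,X_{f_J}$. We replace the layers by these variables one at a time.

Fix $j$, a tail, $E$ and a real number $b$. Condition on the signs outside the support of $f_j$, which fixes $g_{j+1}$. The function $h\mapsto\|(g_{j+1}+Hh-b)_+\|_E$ is convex and $\sqrt2$-Lipschitz. Every coordinate of $HDf_j$ has the law of $X_j$. So (P2) gives, with probability at least $1-e^{-2\nu_jd}$,
$$\Big|\,\|(g_j-b)_+\|_E-\big(\mathbb E_{X}\|(g_{j+1}+X_j-b)_+\|_E^2\big)^{1/2}\Big|\lesssim\lambda_j\sqrt{\nu_j}.\tag{7}$$
Take a union bound over $j$, the tails, $E$, and $b$ in a grid of mesh $1/d$ in $[-10\sqrt d,10\sqrt d]$. Both terms in (7) are 1-Lipschitz in $b$ and vanish for $b\ge10\sqrt d$. So whp (7) holds for all $b\ge-10\sqrt d$.

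Put $N_j=(\mathbb E_X\|(g_j+X_0+\dots+X_{j-1}-a)_+\|_E^2)^{1/2}$. Apply (7) with $b=a-X_0-\dots-X_{j-1}\ge-10\sqrt d$. The triangle inequality in $L_2$ gives $|N_j-N_{j+1}|\lesssim\lambda_j\sqrt{\nu_j}$. The two quantities in the lemma are $N_0$ and $N_{J+1}$. ∎

**Proposition 5.2.** Let $Y$ be $\eta$-tame, with $\eta\le\frac12$. Whp, for all nonzero $y\in Y$, all $\tau\ge0$ and all nontrivial characters $\chi$,
$$\|S_\tau HDy\|\lesssim e^{-c\tau^2/\|y\|^2}+\eta\log(1/\eta),\tag{8}$$
$$|\langle\chi,(S_\tau HDy)^2\rangle|\lesssim\sqrt\eta.\tag{9}$$

*Proof. Step 1: a chain.* Let $Y'$ be as in the definition of tameness. Put $\mathcal N_{-1}=Y'$. For $j\ge0$ let $\mathcal N_j$ be a net attaining $e_{2^j}(Y')$. Let $J$ be the first $j\ge0$ with $\mathcal N_j=\{0\}$; then $J\le\log_2d$.

For $y\in Y$, choose $\pi_{-1}\in Y'$ within $\eta$ of $y$, and let $\pi_j\in\mathcal N_j$ be a net point for $\pi_{-1}$. Define
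$$y_j=[\pi_{j-1}-\pi_j]_{2^{j+1}}\quad(0\le j\le J),\qquad p_j=\sum_{i\ge j}y_i,\qquad\tilde y=p_0.$$
By (1), $\|y-\tilde y\|\le3\eta$. Also $|\tilde y-p_j|\le2^{j+1}$ pointwise. The tails $(y_i)_{i\ge j}$ have rate at most
$$\nu_j=\sum_{i=j-1}^{J-1}\big(\nu_*+\operatorname{rate}(\mathcal N_i)\big),\qquad\text{and}\qquad\sum_{j=0}^J2^j\sqrt{\nu_j}\le4\eta.$$

*Step 2: disjoint layers.* For $1\le j\le J$, let $G_j$ be the set of $x$ for which $j$ is the largest index with $|p_j(x)|\ge2^{j+2}$. Let $G_0$ be the rest of $G$. Each $G_j$ is determined by $(y_i)_{i\ge j}$. On $G_j$ we have $|p_{j+1}|<2^{j+3}$, and hence $|p_i|\le12\cdot2^j$ for all $i\le j$. If $j\ge1$, then also $|\tilde y|\ge2^{j+1}$ on $G_j$.

For $n\ge0$ put $F_n=\sum_jp_{(j-n)_+}1_{G_j}$. The bounds above give $|\tilde y-F_n|\le2^{-n}|\tilde y|$ pointwise. As $y$ varies, the $F_n$ form a family as in Lemma 5.1, with cost
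$$\lesssim\sum_j2^j\sqrt{\nu_{(j-n)_+}}\lesssim2^n\eta.$$
For $n\ge1$, the differences $F_n-F_{n-1}=\sum_{i=0}^{J-n}y_i1_{G_{i+n}}$ form such a family with cost $\lesssim\eta$, and they have norm at most $3\cdot2^{-n}\|\tilde y\|$. Apply Lemma 5.1 to all these families for $n\le n_0=\lceil\log_2(1/\eta)\rceil\lesssim\log d$.

*Step 3: conclusion.* The bound (8) is trivial if $\|y\|\le\eta$, so assume $\|\tilde y\|\le4\|y\|$. Up to an error of norm $O(\eta)$, the vector $y$ is the sum of $h_0=F_0$ and the vectors $h_n=F_n-F_{n-1}$, $1\le n\le n_0$. Lemma 5.1 and (2) give
$$\|S_{2^{-n-1}\tau}HDh_n\|\lesssim2^{-n}e^{-c\tau^2/\|y\|^2}+\eta.$$
Summing by (1) proves (8).

For (9), choose $n$ with $2^n$ comparable to $\eta^{-1/2}$. Both $\|y-F_n\|$ and the cost of the $F_n$ are $O(\sqrt\eta)$. So the norms $\|(\pm HDy-\tau)_+\|_E$ on the two level sets of $\chi$ differ by $O(\sqrt\eta)$. They are at most $\sqrt2$, so their squares also differ by $O(\sqrt\eta)$. Adding over the two signs gives (9). ∎

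**Lemma 5.3.** Fix $Y\subset2B$ and a dyadic $\Lambda$. Whp over $\Omega$, all $y\in Y$ satisfy
$$\|1_\Omega S_{5\Lambda}y\|\lesssim\sqrt\rho\,\|S_{\Lambda/2}y\|+\sum_{\lambda\ge\Lambda,\ \lambda\text{ dyadic}}e_\lambda(Y).$$
If $Y$ is $\eta$-tame with $\eta\le1$, the sum may be replaced by $\eta$.

*Proof.* Fix a dyadic $\lambda\le\sqrt d$ and a net attaining $\theta=e_\lambda(Y)$. Write $y=n+b+r$, with $n$ in the net, $|b|\le\lambda$ and $\|r\|\le\theta$. Put $E_n=\{|n|>3\lambda\}$. Outside the set $\{|r|>\lambda\}$, which has measure at most $\theta^2/\lambda^2$, we have
$$\{|y|>5\lambda\}\subset E_n\subset\{|y|>\lambda\}.$$
Whp $\mu(\Omega\cap E_n)\lesssim\rho\mu(E_n)+\theta^2/\lambda^2$ for all $n$. This is trivial if the net is $\{0\}$, and otherwise follows from (P4) with $\nu=\theta^2/\lambda^2$. Hence
$$\lambda^2\mu(\Omega\cap\{|y|>5\lambda\})\lesssim\rho\lambda^2\mu\{|y|>\lambda\}+e_\lambda(Y)^2.$$
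For $\lambda>\sqrt d$ the left side is zero. Sum over dyadic $\lambda\ge\Lambda$ and take square roots. For the last claim, apply this to $Y'$. ∎

## 6. Two blocks tame, three blocks flatten

**Proposition 6.1.** Let $\kappa\ge\nu_*$ be small and let $T\subset B$ have rate at most $\kappa$. Whp the set $Y=HD'HDT$ is $\kappa^{1/2-\gamma}$-tame.

*Proof.* Put $L=\log(1/\kappa)$. By Lemma 3.2, applied conditionally on $D$, whp $e_\lambda(Y)$ obeys the bound (4) for all $\lambda$.

Suppose first that $\kappa<d^{-1/40}$. There are $O(L)$ dyadic heights below $\sqrt d$. Each contributes $\lesssim\sqrt\kappa\,(L+d^{c_0/2})\lesssim\kappa^{1/2-\gamma/2}$. So we can take $Y'=Y$.

Now suppose $\kappa\ge d^{-1/40}$. Take $V,W$ from Theorem 4.1 with $\kappa^{-16}\le\Lambda<2\kappa^{-16}$. Note that $\Lambda\le2d^{2/5}\le\sqrt d$, since $d\ge1/\kappa$ is large. The set $V$ is $C\kappa^2$-tame. By (8), whp over $D'$,
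$$HD'v\in C\sqrt L\,\|v\|B_\infty+C\kappa B\qquad\text{for all }v\in V.$$
By tameness, $V$ has a $\kappa$-dense subset $V_0$ of rate at most $\kappa$. Condition on $D'$, apply (P1) to the bounded parts for all pairs in $V_0\times T$, and pass to $V$ by density. Whp,
$$|\langle HD'v,Dt\rangle|\lesssim\sqrt{\kappa L}\,\|v\|+\kappa\qquad(v\in V,\ t\in T).\tag{10}$$

For each $t\in T$, split $D'HDt=v_t+Hw_t$ by Theorem 4.1(a). Then
$$\|v_t\|^2\le\langle v_t,D'HDt\rangle=\langle HD'v_t,Dt\rangle.$$
So (10) forces $\|v_t\|\lesssim\sqrt{\kappa L}$. Thus $HD'HDt$ is within $C\sqrt{\kappa L}$ of $w_t$.

Take $Y'=\{w_t:t\in T\}$, which has rate at most $\kappa$. Since $Y'\subset W$, the heights $\lambda\ge\Lambda$ contribute $O(\kappa^2)$ in total. Each of the $O(L)$ heights $\lambda<\Lambda$ has $\lambda\sqrt{\nu_*}\lesssim d^{-1/80}\le\sqrt\kappa$. So it contributes
$$e_\lambda(Y')\le e_\lambda(Y)+C\sqrt{\kappa L}\lesssim\sqrt\kappa\,L.$$
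Therefore $Y$ is $C\sqrt\kappa L^2$-tame. ∎

**Corollary 6.2.** Let $\kappa\ge1/d$ be small and let $T\subset B$ have rate at most $\kappa$. Whp,
$$\|S_\tau At\|\lesssim e^{-c\tau^2}+\kappa^{0.49}\qquad(t\in T,\ \tau\ge0).\tag{11}$$

*Proof.* Apply Proposition 6.1 to $D_1,D_2$ with the parameter $\max(\kappa,\nu_*)\le\kappa^{1-c_0}$. Then apply (8) to $D_3$. ∎

This will suffice when $\rho>\sqrt\kappa$. For smaller samples we need the exact order $\sqrt\kappa$ on the sampled coordinates.

## 7. Weakly correlated Gaussian vectors

In this section $\kappa\ge1/d$ is small, $L=\log(1/\kappa)$ and $q=2\lceil L\rceil$. The set $T\subset B$ has rate at most $\kappa$, and $g,g'$ are independent standard Gaussian vectors. Define the seminorm
$$\|h\|_T=\max_{t\in T}\ \min\{\|f_1\|_1+\sqrt\kappa\,\|f_2\|:f_1+f_2=ht\}.$$
It satisfies $\|h\|_T\le\|h\|$ and $\|h\|_T\le\sqrt\kappa\,\|h\|_\infty$. By (P1), for any fixed family of vectors $h$ of rate at most $\kappa$, with probability at least $1-e^{-\kappa d}$,
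$$\max_{t\in T}|\langle h,Dt\rangle|\lesssim\|h\|_T\quad\text{for all }h\text{ in the family}.\tag{12}$$
For $h=g$, each minimum in the definition has mean at most $\sqrt\kappa$ and is 1-Lipschitz for $\|\cdot\|$. Gaussian concentration therefore gives $\mathbb E\|g\|_T\lesssim\sqrt\kappa$.

We use two known inequalities.

*Pisier's inequality* [Pi, Theorem 2.2]. For a Lipschitz map $f:\mathbb R^d\to\mathbb R^d$ with derivative $f'$,
$$\mathbb E\|f(g)-\mathbb Ef(g)\|_T\le\tfrac\pi2\,\mathbb E\|f'(g)g'\|_T.$$

*The matrix Rosenthal inequality* [MJCFT, Corollary 7.4]. Write $\|M\|_{(p)}=(d^{-1}\mathbb E\operatorname{tr}|M|^p)^{1/p}$. For independent positive semidefinite matrices $M_i$ and $p\ge4$,
$$\Big\|\sum_iM_i\Big\|_{(p)}\lesssim\Big\|\sum_i\mathbb EM_i\Big\|_{\rm op}+p\Big(\sum_i\|M_i\|_{(p)}^p\Big)^{1/p}.$$

In the next two lemmas, $\kappa\le\delta\le1$ and $P$ is a matrix with
$$0\preceq P\preceq\mathrm{Id},\qquad P_{xx}\le\delta,\qquad|P_{xy}|\le\beta:=\delta^2/q^2\quad(x\ne y).\tag{13}$$
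Let $R_s$ be a diagonal matrix of independent Bernoulli($s$) variables.

**Lemma 7.1.** For $0\le s\le1$, we have $\|R_sPR_s\|_{(2q)}\lesssim\delta+s^{1/4}$.

*Proof.* It suffices to treat the off-diagonal part $P_0$ of $P$, which has operator norm at most 1. Expanding the trace shows that $F(s)=\|R_sP_0R_s\|_{(2q)}^{2q}$ is a polynomial $\sum_{n\le2q}a_ns^n$. On $[0,1]$ we have $0\le F\le1$.

Let $s\le s_0:=q\beta^2$. With an independent $\Pi$ distributed as $R_{1/2}$, we have $P_0=4\,\mathbb E\,\Pi P_0(\mathrm{Id}-\Pi)$. It follows that $\|R_sP_0R_s\|_{(2q)}\le4\|R_sP_0R_s'\|_{(2q)}$, where $R_s'$ is an independent copy of $R_s$. Now
$$R_s'P_0R_sP_0R_s'=\sum_x(R_s)_{xx}\,b_xb_x^{\mathsf T},$$
where $b_x$ is column $x$ of $R_s'P_0$. The variable $\|b_x\|_{\ell_2}^2$ has mean at most $s$ and is a sum of independent terms in $[0,\beta^2]$. So its $L_q$ norm is $\lesssim s+q\beta^2$. The matrix Rosenthal inequality, applied conditionally on $R_s'$, gives $\|R_sP_0R_s'\|_{(2q)}^2\lesssim qs_0$. Thus $F\le(Cqs_0)^q$ on $[0,s_0]$.

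Markov's coefficient inequality gives $|a_n|r^n\le C^q\max_{[0,r]}|F|$ for every $r>0$. Use $r=s_0$ for $n\le q/2$, and $r=1$ for $n>q/2$. For all $s\in[0,1]$ we get
$$F(s)\le C^q\big((q\sqrt{s_0})^q+s^{q/2}\big).$$
Since $q\sqrt{s_0}\le\delta^2$, the lemma follows. ∎

**Lemma 7.2.** $\mathbb E\|P^{1/2}g\|_T\lesssim\delta^{1/32}\sqrt\kappa$.

*Proof.* For $M\succeq0$ put
$$N(M)=\min_{\omega\ge0}\big\{\kappa\omega+d^{-1}\operatorname{tr}(M-\omega)_+\big\}.$$
This function is convex, positively homogeneous and monotone, and depends only on the nonzero eigenvalues. The expected seminorm of a centered Gaussian vector increases with its covariance. Since $M\preceq\omega\,\mathrm{Id}+(M-\omega)_+$, we get
$$\mathbb E\|M^{1/2}g\|_T\lesssim\sqrt{N(M)}.\tag{14}$$
For a vector $a\ge0$, put $\mathsf n(a)=N(P^{1/2}\operatorname{diag}(a)P^{1/2})$. Then $\mathsf n(a)\le\|a\|_1$.

Let $\omega_s=C(\delta+s^{1/4})$ be $e$ times the bound in Lemma 7.1. Since $(x-\omega)_+\le\omega(x/\omega)^{2q}$, a random set $\Gamma_s$ with indicator matrix $R_s$ satisfies
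$$d^{-1}\mathbb E\operatorname{tr}(R_sPR_s-\omega_s)_+\lesssim\kappa^2,\qquad\mathbb E\,\mathsf n(1_{\Gamma_s})\lesssim\kappa(\delta+s^{1/4}).\tag{15}$$

Let $h=P^{1/2}g$, $\theta=\delta^{1/32}$ and $I=\{|h|>\theta\}$. We have $\|[h]_\theta\|_T\le\theta\sqrt\kappa$. The map $g\mapsto S_\theta h$ is odd, with derivative $1_IP^{1/2}$ almost everywhere. Pisier's inequality and (14) give $\mathbb E\|S_\theta h\|_T\lesssim(\mathbb E\,\mathsf n(1_I))^{1/2}$. It remains to show $\mathbb E\,\mathsf n(1_I)\lesssim\theta^2\kappa$.

Let $s=\delta^{1/2}$ and take $\Gamma_s$ independent of $h$. By Jensen's inequality, $\mathbb E\,\mathsf n(1_I)\le s^{-1}\mathbb E\,\mathsf n(1_{I\cap\Gamma_s})$. Given $\Gamma_s$, the vector $1_{\Gamma_s}h$ has covariance $M=R_sPR_s$. Realize it as $h_1+h_2$, with independent Gaussian summands of covariances $\min(M,\omega_s)$ and $(M-\omega_s)_+$. By (15), $\mathbb E\|h_2\|^2\lesssim\kappa^2$.

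Choose a further independent centered Gaussian vector $h_3$ so that $h_1+h_3$ has covariance $\omega_s\mathrm{Id}$. Each coordinate of $h_3$ is symmetric, so pointwise
$$1_{I\cap\Gamma_s}\le1_{\{|h_1|>\theta/2\}}+4h_2^2/\theta^2\le2\,\mathbb E_{h_3}1_{\{|h_1+h_3|>\theta/2\}}+4h_2^2/\theta^2.$$
The set $\{|h_1+h_3|>\theta/2\}$ has the law of $\Gamma_p$, where
$$p\le2e^{-\theta^2/8\omega_s}\le2\exp(-c\delta^{-1/16})\lesssim\delta^4.$$
By (15) and $\kappa\le\delta$, we conclude that $\mathbb E\,\mathsf n(1_I)\lesssim\delta^{-1/2}(\kappa\delta+\kappa^2\theta^{-2})\lesssim\kappa\delta^{7/16}\le\theta^2\kappa$. ∎

From now on, $\alpha=1/256$.

**Lemma 7.3.** Suppose that $v\in B$ satisfies, for all $\tau\ge0$ and all nontrivial characters $\chi$,
$$\|S_\tau v\|\lesssim e^{-c\tau^2}+\kappa^\alpha,\qquad|\langle\chi,(S_\tau v)^2\rangle|\lesssim\kappa^\alpha.\tag{16}$$
Then $\mathbb E\|HD[v]_L\|_T\lesssim\sqrt\kappa$.

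*Proof.* By Jensen's inequality we may replace the signs by Gaussians, at the cost of a factor $\sqrt{\pi/2}$. For integers $1\le n\le L$, put
$$\psi_n=\tfrac12\big((S_nv)^2-2(S_{n+1}v)^2+(S_{n+2}v)^2\big),\qquad P_n=H\operatorname{diag}(\psi_n)H.$$
Then $0\le\psi_n\le\min(1,(S_nv)^2)$, and $\psi_n=1$ where $|v|\ge n+2$. Hence $[v]_L^2\lesssim1+\sum_nn\psi_n$. So the covariance of $H(g[v]_L)$ is at most $C(\mathrm{Id}+\sum_nnP_n)$.

The entries of $P_n$ are the numbers $\langle\chi,\psi_n\rangle$, with $\chi$ trivial exactly on the diagonal. By (16), and because $\kappa$ is small, $P_n$ satisfies (13) with $\delta=\min(1,Cn^{-64})$. Lemma 7.2 bounds the expectation by $C\sqrt\kappa\,(1+\sum_n\sqrt n\,n^{-2})\lesssim\sqrt\kappa$. ∎

## 8. The sampled coordinates

**Proposition 8.1.** Let $\kappa\ge1/d$ be small and let $\rho\le\sqrt\kappa$. Let $T\subset B$ be fixed. Let $Z\subset K_\kappa$ depend only on $\Omega$ and consist of vectors supported in $\Omega$. Suppose both sets have rate at most $\kappa$. Then, with probability at least $1-e^{-\kappa d}-d^Ce^{-\nu_*d}$,
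$$|\langle z,At\rangle|\lesssim\sqrt{\kappa\log(e+\rho/\kappa)}\qquad(z\in Z,\ t\in T).$$

*Proof.* We have $\langle z,At\rangle=\langle D_3Hz,\,HD_2(HD_1t)\rangle$.

Suppose $\kappa\le d^{-2/3}$. Then $\|Hz\|_\infty\le\sqrt{\kappa d}\le d^{1/6}$. By Hoeffding's inequality, whp $\|HD_1t\|_\infty\lesssim d^{1/6}$ for all $t\in T$. So (P3) gives the bound $C(\sqrt\kappa+\kappa d^{1/3})\lesssim\sqrt\kappa$.

Now suppose $\kappa>d^{-2/3}$. Put $L=\log(1/\kappa)$ and $\kappa'=\kappa^{1+\alpha}\ge\nu_*$. Apply Lemmas 3.2 and 3.1 at height $\kappa^{-\alpha}$, and move the nets inside $HD_1T$ and $HZ$. Whp we obtain maps $t\mapsto t'\in T$ and $z\mapsto z'\in Z$ whose images $T'$ and $Z'$ have rate at most $\kappa'$. We also obtain vectors $b_t,a_z\in2B\cap2\kappa^{-\alpha}B_\infty$ with
$$\|HD_1(t-t')-b_t\|\lesssim\kappa,\qquad\|H(z-z')-a_z\|\lesssim\kappa.$$
Here $t'$ and $b_t$ depend only on $D_1$, while $z'$ and $a_z$ depend only on $\Omega$. Write
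$$\langle z,At\rangle=\langle z,At'\rangle+\langle z-z',A(t-t')\rangle+\langle z',A(t-t')\rangle.$$
Each estimate below holds whp, for all $z$ and $t$.

*First term.* Condition on $D_1$ and apply Proposition 6.1 to $HD_1T'$, with the diagonals $D_2,D_3$ and the parameter $\kappa'$. Since $(1+\alpha)(\frac12-\gamma)\ge\frac12$, the set $AT'$ is $\sqrt\kappa$-tame. It is independent of $\Omega$. Let $\Lambda$ be dyadic and comparable to a large constant times $\sqrt{\log(e+\rho/\kappa)}$. Lemma 5.3 and (11) give
$$\|1_\Omega S_{5\Lambda}At'\|\lesssim\sqrt\rho\,(e^{-c\Lambda^2}+\kappa^{0.49})+\sqrt\kappa\lesssim\sqrt\kappa.$$
Since $z\in K_\kappa$ is supported in $\Omega$, we get $|\langle z,At'\rangle|\le5\Lambda\sqrt\kappa+C\sqrt\kappa$.

*Second term.* It equals $\langle D_3a_z,HD_2b_t\rangle+O(\kappa)$. By (P3), its absolute value is $\lesssim\sqrt\kappa+\kappa^{1-2\alpha}\lesssim\sqrt\kappa$.

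*Third term.* We first show that $HZ$ is tame. Take $V,W$ from Theorem 4.1, now with $\Lambda$ comparable to $\kappa^{-1/8}$. By Lemma 5.3, all $w\in W$ satisfy
$$\|1_\Omega w\|\lesssim\Lambda\sqrt\rho+\Lambda^{-1/8}\lesssim\kappa^{1/64}.$$
For $z\in Z$, split $Hz=v+Hw$. Then $\|w\|^2\le\langle Hw,Hz\rangle=\langle w,z\rangle\le\|1_\Omega w\|$. So $HZ\subset V+C\kappa^{1/128}B$, and $HZ$ is $C\kappa^{1/128}$-tame. By Proposition 5.2, applied to $D_3$ conditionally on $\Omega$, all the vectors $v_z=HD_3Hz$ satisfy (16).

Put $h_{z'}=HD_2[v_{z'}]_L$. Then
$$\langle z',A(t-t')\rangle=\langle S_Lv_{z'},D_2b_t\rangle+\langle h_{z'},D_1t\rangle-\langle h_{z'},D_1t'\rangle+O(\kappa).$$
We have $\|S_Lv_{z'}\|\lesssim\kappa^\alpha$ and $\|b_t\|_\infty\le2\kappa^{-\alpha}$. So (P1) for $D_2$ bounds the first summand by $C\sqrt\kappa$.

By Lemma 7.3 and (P2) for $D_2$, with a union bound over $Z'$,
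$$\|h_{z'}\|_T\lesssim\sqrt\kappa+L\sqrt{\kappa'}\lesssim\sqrt\kappa.$$
The vectors $h_{z'}$ are independent of $D_1$, and both $t$ and $t'$ lie in $T$. So (12) bounds the other two summands by $C\sqrt\kappa$. ∎

## 9. Proofs of the main results

**Proposition 9.1.** Let $k\ge1$ be an integer, and let $T\subset B$ have at most $e^k$ elements. With probability at least $1-2e^{-k}-d^Ce^{-d^{c_0}}$,
$$\big|\rho^{-1}\|1_\Omega At\|^2-\|t\|^2\big|\lesssim\sqrt{k/m}+k/m\qquad(t\in T).$$
For $k\ge d$ this holds surely.

*Proof.* Put $\kappa=k/d$. The left side is always at most $d/m$, so we may assume that $\kappa$ is small. Write $y=At$, and assume (11).

Suppose $\rho\le\sqrt\kappa$. Let $Z$ be the union of $\frac12$-nets of the unit spheres on all subsets of $\Omega$ of size $\min(k,m)$. Its rate is at most $\bar\kappa=4\kappa\log(e+\rho/\kappa)$, which is small. Proposition 8.1 with the parameter $\bar\kappa$ gives
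$$\|1_\Omega y\|_{[\kappa]}\lesssim\sqrt\kappa\,\log(e+\rho/\kappa).\tag{17}$$
If $k\ge m$, then $\rho\le\kappa$, and (17) says that $\|1_\Omega y\|^2\lesssim\kappa$. This proves the claim in that case.

Now let $k<m$, with $\rho$ arbitrary. Put $\varepsilon=\sqrt{\kappa/\rho}\in[\sqrt\kappa,1)$, so that $\rho\varepsilon=\sqrt{\rho\kappa}=\kappa/\varepsilon$. Put $\tau^2=C_1/\varepsilon$, with the absolute constant $C_1$ so large that the bound in (17) is at most $\tau\sqrt\kappa$. Split $y^2=f_1+f_2$, where $f_1=\min(y^2,\tau^2)$. It suffices to show $|\langle1_\Omega-\rho,f_i\rangle|\lesssim\rho\varepsilon$ for $i=1,2$.

By (11),
$$\|f_1\|^2=\int_0^\tau4s^3\mu\{|y|>s\}\,ds\le16\int_0^\tau s\,\|S_{s/2}y\|^2\,ds\lesssim1+\tau^2\kappa^{0.98}\lesssim1.$$
So (P4), conditionally on $A$, gives $|\langle1_\Omega-\rho,f_1\rangle|\lesssim\sqrt{\rho\kappa}+\kappa\tau^2\lesssim\rho\varepsilon$ for all $t\in T$.

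Next, $\|f_2\|_1\le4\|S_{\tau/2}y\|^2\lesssim e^{-c/\varepsilon}+\kappa^{0.98}\lesssim\varepsilon$. It remains to bound $\langle1_\Omega,f_2\rangle$.

- If $\rho>\sqrt\kappa$, then $\varepsilon<\kappa^{1/4}$. So $\langle1_\Omega,f_2\rangle\le\|f_2\|_1\lesssim\kappa^{0.98}\le\sqrt{\rho\kappa}=\rho\varepsilon$.
- If $\rho\le\sqrt\kappa$, then by (17) fewer than $k$ points of $\Omega$ have $|y|>\tau$. So $\langle1_\Omega,f_2\rangle\le\|1_\Omega y\|_{[\kappa]}^2\le\kappa\tau^2\lesssim\rho\varepsilon$. ∎

**Proof of Theorem 1.1.** In this proof $|x|$ is the ordinary Euclidean norm. By scaling, Proposition 9.1 bounds $\big||\Phi x|^2-|x|^2\big|$ on finite subsets of the Euclidean unit ball. Since $|\Phi t|\le\sqrt{d/m}$, we may assume that $d$ is large.

By Talagrand's majorizing measure theorem [Ta], there are sets $T_n\subset T$ of size at most $2^{2^n}$ and maps $\pi_n:T\to T_n$ with
$$\sup_{t\in T}\sum_{n\ge0}2^{n/2}|t-\pi_n(t)|\lesssim\mathrm w(T).$$
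Write $\pi_n-\pi_{n-1}=\Delta_na_n$, with $\Delta_n\ge0$ and $|a_n|=1$ (or $a_n=0$ if $\Delta_n=0$). Put $b_n=(\pi_n+\pi_{n-1})/2$. Then $\sum_n2^{n/2}\Delta_n\lesssim\mathrm w(T)$.

Choose $n_0$ with $C_2u\le2^{n_0}<2C_2u$, for a large constant $C_2$. For each $n\ge n_0$, apply Proposition 9.1 with $k=2^{n+3}$ to all the vectors $\pi_n$, $a_n$ and $(a_n\pm b_n)/2$. Only $O(\log d)$ values of $n$ can fail. So the total failure probability is at most $e^{-u}$ when $u\le d^{c_0/2}$.

Let $n_1$ be the least $n\ge n_0$ with $2^n\ge m$. Put $Q(x,y)=\Phi x\cdot\Phi y-x\cdot y$. For $n_0<n\le n_1$, polarization gives
$$|Q(\pi_n,\pi_n)-Q(\pi_{n-1},\pi_{n-1})|=2\Delta_n|Q(a_n,b_n)|\lesssim2^{n/2}\Delta_n/\sqrt m.$$
With $\zeta=(\mathrm w(T)+\sqrt u)/\sqrt m$, summing gives $|Q(\pi_{n_1},\pi_{n_1})|\lesssim\zeta+\zeta^2$. For $s\ge0$ we have $|s-1|\le\min(|s^2-1|,|s^2-1|^{1/2})$. Hence $\big||\Phi\pi_{n_1}|-1\big|\lesssim\zeta$.

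For $n>n_1$ we have $|\Phi a_n|\lesssim2^{n/2}/\sqrt m$. So $|\Phi(t-\pi_{n_1})|\lesssim\mathrm w(T)/\sqrt m$, and the theorem follows. ∎

**Proof of Corollary 1.2.** For (a), the set of normalized differences has width $\lesssim\sqrt{\log n}$. For (b), the set of $s$-sparse unit vectors has width $\lesssim\sqrt{s\log(ed/s)}$.

(c) Let $\sigma$ be a small constant with $1/\sigma$ dyadic. The claim is trivial for $d<1/\sigma$. Otherwise, apply Corollary 6.2 to $Z_\sigma$ with $\tau=\sigma^{-1/4}$. For all $z\in Z_\sigma$ we get $\|Az\|_{[\sigma]}\le\tau\sqrt\sigma+\|S_\tau Az\|\le\frac14$. Hence $\|1_EA1_{E'}\|_{\rm op}\le\frac12$ whenever $\mu(E),\mu(E')\le\sigma$.

Given $x$ with $\|x\|=1$, let $E'$ and $E$ carry the $\sigma d$ largest coordinates of $x$ and of $Ax$. The remaining parts have norms at most $\|x\|_1/\sqrt\sigma$ and $\|Ax\|_1/\sqrt\sigma$. So
$$1=\|Ax\|\le\tfrac12+(\|x\|_1+\|Ax\|_1)/\sqrt\sigma,$$
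which is (c) in normalized form.

(d) Fix a probability measure on the sphere, and let $p_\Phi$ be the measure of the set on which $\Phi$ has error greater than $\varepsilon$. Draw $n=\lceil1/\delta\rceil$ independent points and apply Theorem 1.1 with $u=1$. This gives $\mathbb E(1-p_\Phi)^n\ge1-1/e>1/e$. So some value of $\Phi$ has $p_\Phi\le1/n\le\delta$. There are finitely many values of $\Phi$, and hence finitely many failure patterns of unit vectors. The minimax theorem for this finite game gives the required distribution. ∎
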